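# Uniqueness in law and spontaneous stochasticity for white noise solutions of the 2D Euler equations with transport noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flandoli and Luo constructed white noise solutions of the two-dimensional Euler equations with transport noise and left their uniqueness open. We settle the problem for Kraichnan noise of spatial regularity $0<\alpha<\frac12$ and any positive intensity. Solutions with square-integrable densities are unique in law, Markov and exponentially mixing. Point vortex, Galerkin and viscous Galerkin approximations all converge to the same law. Nevertheless, there is no strong solution: in equilibrium, the variance of the Fourier mode $p$ at time $t$, given the initial datum and the entire noise, is comparable to $\min(1,|p|^2t^{1/(1-\alpha)})$. For the Fokker–Planck equation we also treat the critical case $\alpha=\frac12$. The main tool is a regularity estimate for the $n$-point Kraichnan operator that is uniform in $n$.

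## 1. Introduction

### 1.1 The problem and earlier work

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, with normalized Lebesgue measure, consider

$$
d\omega+u\cdot\nabla\omega\,dt+\sum_{k\in\mathbb Z_0^2}\sigma_k\cdot\nabla\omega\circ dW^k=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \sigma_k=\theta\,\frac{\nabla^\perp e_k}{|k|^{2+\alpha}}. \tag{1}
$$

Here $\mathbb Z_0^2=\mathbb Z^2\setminus\{0\}$, $e_k=e^{ik\cdot x}$, $\nabla^\perp=(\partial_2,-\partial_1)$ and $\alpha,\theta>0$. The $W^k$ are complex Brownian motions with $W^{-k}=\overline{W^k}$ and $[W^k,W^l]_t=t\mathbf 1_{k+l=0}$. Up to normalization, this is the noise of [FL1, FL2] with $\gamma=2+\alpha$. The law $\mu$ of spatial white noise, called the enstrophy measure, is formally invariant.

For $\theta=0$, solutions with marginals $\mu$ were constructed by Albeverio and Cruzeiro [AC], and later from point vortices by Flandoli [F]. For $\theta>0$, Flandoli and Luo [FL1, FL2] constructed solutions with marginals $\rho_t\mu$ by compactness. They showed that $\rho_t$ solves a Fokker–Planck equation and satisfies a gradient estimate, and asked whether this leads to uniqueness. Their proposed route needed $\gamma=2$, where the approximations degenerate [FL2]. After renormalization at $\gamma=2$ one obtains a different equation, Navier–Stokes with additive white noise [FL3].

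The best uniqueness results we know of fall into two groups.

* **White noise vorticity, with viscosity and additive noise.** See Da Prato–Debussche [DD] and, for a hyperviscous model, Gubinelli–Turra [GT].
* **Transport noise, with function-valued vorticity.** After work of Galeati–Luo [GL] on a regularized model, Coghi–Maurelli [CM] proved pathwise uniqueness for Euler with $L^p$ vorticity. Jiao–Luo [JL] and Bagnara–Galeati [BG] extended this to data in $L^p\cap\dot H^{-1}(\mathbb R^2)$ with $p\ge1/(1-\alpha)$. Luo–Tang [LT] treat $L^2$ data on the torus for small $\alpha$.

White noise is not a function and has infinite kinetic energy. To our knowledge, no uniqueness result for white noise solutions of (1) was known for any $\alpha$ or $\theta$.

### 1.2 Setting

Write $\omega_p=\int\omega e_p$ and $k\wedge p=k_1p_2-k_2p_1$. Under $\mu$, the $\omega_p$, $p\in\mathbb Z^2_0$, are standard complex Gaussians, independent apart from $\omega_{-p}=\overline{\omega_p}$. We discard the spatial mean, which is conserved and does not affect the other modes. All lattice sums run over nonzero indices. Put

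$$
s_k(p)=\theta\,\frac{k\wedge p}{|k|^{2+\alpha}},\qquad \nu(p)=\sum_ks_k(p)^2=\kappa|p|^2,
$$

$$
b(l,m)=\tfrac12(l\wedge m)\big(|m|^{-2}-|l|^{-2}\big),\qquad B_p(\omega)=\sum_{l+m=p}b(l,m)\,\omega_l\omega_m .
$$

If $l+m=p$ and $r=\min(|l|,|m|)$, then $|b(l,m)|\le |p|r^{-1}\min(1,|p|/r)$. So $B_p$ converges in the second Wiener chaos. With $\|\cdot\|$ the norm of $L^2(\mu)$,

$$
\|B_p\|^2=2\sum_{l+m=p}b(l,m)^2\le C|p|^2\log(2+|p|). \tag{2}
$$

**Definition.** A *solution* on $[0,T]$ consists of $(\mathcal F_t)$-Brownian motions $W=(W^k)$ and an adapted process $\omega$ with continuous Fourier coefficients, such that:

* $\omega(t)$ has law $\rho_t\mu$, with $\sup_t\|\rho_t\|<\infty$;
* for every $p$,

$$
d\omega_p=\Big(B_p(\omega)-\tfrac12\nu(p)\omega_p\Big)dt+\sum_ks_k(p)\,\omega_{p+k}\,dW^k. \tag{3}
$$

Equation (3) is the Itô weak vorticity formulation of (1), tested against $e_p$. The definition includes the $\rho$-white noise solutions of [FL1, Definition 1.1] with integrability exponent $q\ge2$, and in particular all solutions constructed there.

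Let $\mathcal P$ be the space of polynomials in finitely many $\omega_p$, and let $\partial_p=\partial/\partial\omega_p$. On $\mathcal P$ define

$$
D_k=\sum_ps_k(p)\omega_{p+k}\partial_p,\qquad S=\tfrac12\sum_kD_{-k}D_k,\qquad A=\sum_pB_p\partial_p,\qquad L=S+A.
$$

Itô's formula reads $dF(\omega)=LF\,dt+\sum_kD_kF\,dW^k$.

A *weak solution of the Fokker–Planck equation* is a $\rho\in L^2(0,T;L^2(\mu))$ such that

$$
\langle F,\rho_t\rangle=\langle F,\rho_0\rangle+\int_0^t\langle LF,\rho_s\rangle\,ds\qquad\text{for all }F\in\mathcal P\text{ and a.e. }t. \tag{4}
$$

We take the version for which (4) holds for every $t$. The solution satisfies the *gradient estimate* if $\sum_k\int_0^T\|D_k\rho_t\|^2dt<\infty$, where $D_k\rho$ is defined by $\langle F,D_k\rho\rangle=-\langle D_{-k}F,\rho\rangle$.

### 1.3 Results

Throughout, $\theta>0$ and $T<\infty$ are arbitrary.

**Theorem 1 (Fokker–Planck equation).** Let $\rho_0\in L^2(\mu)$.

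(a) If $0<\alpha<\frac12$, then (4) has exactly one weak solution. The closure of $(L,\mathcal P)$ generates a contraction semigroup $P_t$ on $L^2(\mu)$, and $\rho_t=P_t^*\rho_0$.

(b) If $\alpha=\frac12$, then (4) has exactly one weak solution satisfying the gradient estimate.

In both cases, with $\bar\rho=\int\rho_0\,d\mu$ and a constant $c_\alpha>0$,

$$
\|\rho_t\|^2+\sum_k\int_0^t\|D_k\rho_s\|^2ds=\|\rho_0\|^2,\qquad \|\rho_t-\bar\rho\|\le e^{-c_\alpha\theta^2t}\|\rho_0-\bar\rho\| .
$$

For the next statement, let $\varepsilon_N\ge0$ tend to $0$, and let $V$ be an independent copy of $W$. The *Galerkin system* freezes the modes $|p|>N$ and evolves the others by

$$
d\omega_p=\sum_{\substack{l+m=p\\|l|,|m|\le N}}b(l,m)\omega_l\omega_m\,dt+\sum_{|p+k|\le N}s_k(p)\omega_{p+k}\circ dW^k-\varepsilon_N|p|^2\omega_p\,dt+\sqrt{2\varepsilon_N}\,|p|\,dV^p. \tag{5}
$$

**Theorem 2 (uniqueness and universality).** Let $0<\alpha<\frac12$, and let $\rho_0\in L^2(\mu)$ be a probability density.

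(a) There is a solution with initial law $\rho_0\mu$, and the joint law of $(\omega,W)$ is unique. The process $\omega$ is Markov with semigroup $P_t$.

(b) The solutions of (5) with initial law $\rho_0\mu$ converge to it in law, jointly with $W$, for every choice of $\varepsilon_N\to0$. The topology is uniform convergence of each coordinate.

(c) If $\rho_0$ is bounded and continuous on $H^{-1-}=\bigcap_{\delta>0}H^{-1-\delta}$, the full sequence of stochastic point vortex systems of [FL1, §2.2] converges to it in law in $C([0,T];H^{-1-})$.

Let $\mathcal G=\sigma(\omega(0),W)$. For the stationary solution, that is $\rho_0=1$, define

$$
v_t(p)=\mathbb E\big|\omega_p(t)-\mathbb E[\omega_p(t)\mid\mathcal G]\big|^2\in[0,1].
$$

This is the mean square error of the best forecast made with exact knowledge of the initial datum and the noise.

**Theorem 3 (spontaneous stochasticity).** Let $0<\alpha<\frac12$.

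(a) There are $c,C>0$, depending only on $\alpha$ and $\theta$, such that for all $t>0$ and all $p$,

$$
c\min\big(1,|p|^2t^{\frac1{1-\alpha}}\big)\le v_t(p)\le C\min\big(1,|p|^2t^{\frac1{1-\alpha}}\big).
$$

Moreover, $v_t(p)\to1$ as $|p|\to\infty$.

(b) For every solution and every $t>0$, the conditional law of $\omega(t)$ given $\mathcal G$ is almost surely not a point mass. No solution is strong, and pathwise uniqueness fails.

Uniqueness in law is therefore the best possible result, in contrast with the function-valued theory. For $\varepsilon_N=0$, the Galerkin solutions are functions of $(\omega(0),W)$. They converge in law, but by Theorem 3(b) no subsequence converges in probability. Randomness enters from infinite wave number and reaches wave number $K$ at a time of order $K^{-(2-2\alpha)}$.

This is the finite predictability horizon proposed by Lorenz [Lo]. Together with a limit law that does not depend on the regularization, it is called Eulerian spontaneous stochasticity; see the survey [EG]. The earlier rigorous examples we know of concern toy models and linear transport, including particle trajectories in the Kraichnan model [BGK, LR]. As in that model, the source of the effect here is the roughness of the noise.

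We prove nothing about uniqueness for $\alpha>\frac12$, for $\theta=0$, or for densities that lie only in $L^q(\mu)$ with $q<2$. Heuristically, $\alpha=\frac12$ is critical: at wave number $K$ the nonlinearity acts at rate $K$, and the noise at rate $K^{2-2\alpha}$.

### 1.4 Method

On the $n$-th Wiener chaos, $S$ is the generator of $n$ particles in the Kraichnan flow. This operator degenerates whenever two particles meet. It has been studied for fixed $n$: see [H] for kernel bounds, and [Fa], where essential self-adjointness on the whole space is stated. We show that its inverse gains $2-2\alpha$ derivatives with a constant independent of $n$. The idea is to take the Fourier transform in one particle and absorb the interaction into the Dirichlet form of the others. What remains is a scalar inequality for a jump process on $\mathbb Z_0^2$.

Several ingredients come from earlier work. That jump process and its coercivity underlie anomalous regularization [CM, GGM, R, LT], and Lemma 4 is a lattice version of estimates in [CM, GGM]. Using a maximum principle to prove essential self-adjointness is familiar for graph Laplacians [W]. The control of the flux between chaoses follows the graded sector method [SVY, GP]. The use of the chaos expansion in $W$ to isolate the noise-measurable part of a solution goes back to [LR].

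Below, constants may depend on $\alpha$ and $\theta$, but never on $n$.

## 2. The $n$-point operator

In this section $0<\alpha<1$. Define symmetric jump rates and their generator by

$$
J(p,q)=s_{q-p}(p)^2=\theta^2\frac{(p\wedge q)^2}{|p-q|^{4+2\alpha}},\qquad \mathcal Jg(p)=\sum_{q}J(p,q)\big(g(q)-g(p)\big),
$$

with $J(p,p)=0$. Then $\sum_qJ(p,q)=\nu(p)$. Pairing $k$ with $-k$ gives

$$
\mathcal Jg(p)=\tfrac12\sum_ks_k(p)^2\big(g(p+k)+g(p-k)-2g(p)\big), \tag{6}
$$

where the terms with $k$ parallel to $p$ are absent.

**Lemma 4.** For $0<m\le2$ there are $R\ge1$ and $c>0$, depending only on $m$ and $\alpha$, such that $g_m(p)=\max(|p|,R)^{-m}$ satisfies

$$
\mathcal Jg_m(p)\le-c\,\theta^2|p|^{2-2\alpha-m}\qquad\text{for all }p\in\mathbb Z_0^2 .
$$

*Proof.* We may take $\theta=1$. With $e=p/|p|$, formula (6) gives

$$
|p|^{m-2+2\alpha}\,\big(\mathcal J|\cdot|^{-m}\big)(p)=|p|^{-2}\sum_k\Phi_e(k/|p|),\qquad \Phi_e(z)=\frac{(e\wedge z)^2}{2|z|^{4+2\alpha}}\big(|e+z|^{-m}+|e-z|^{-m}-2\big).
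$$

The function $\Phi_e(z)$ is jointly continuous away from $z\in\{0,\pm e\}$. Since $|e\wedge z|\le|e\pm z|$ and $m\le2$, it satisfies $|\Phi_e(z)|\le C\min(|z|^{-2\alpha},|z|^{-2-2\alpha})$. By dominated convergence, as $|p|\to\infty$ the Riemann sums converge to

$$
I=\int_{\mathbb R^2}\Phi_e=\mathrm{p.v.}\int_{\mathbb R^2}j(y)\big(|y|^{-m}-1\big)dy,\qquad j(y)=\frac{(e\wedge y)^2}{|y-e|^{4+2\alpha}} .
$$

This number does not depend on $e$.

The principal value may be computed by removing the set $\{|y-e|^2<\epsilon^2|y|\}$. Indeed, this set differs from the disc of radius $\epsilon$ about $e$ by a region of area $O(\epsilon^3)$, on which the integrand is $O(\epsilon^{-1-2\alpha})$. The removed set is invariant under the inversion $y\mapsto y/|y|^2$, which transforms $j(y)\,dy$ into $|y|^{2\alpha-4}j(y)\,dy$. Folding the exterior of the unit disc onto the interior gives

$$
I=\int_{|y|<1}j(y)\big(|y|^{-m}-1\big)\big(1-|y|^{m+2\alpha-4}\big)dy<0,
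$$

because $m+2\alpha<4$.

Choose $R$ so that the Riemann sums are at most $I/2$ for $|p|\ge R$. For such $p$ we have $g_m\le|\cdot|^{-m}$, with equality at $p$, so the claim holds. Each of the finitely many remaining $p$ is a maximum point of $g_m$. At such a point $\mathcal Jg_m(p)<0$, since $J(p,q)>0$ for some $|q|>R$. ∎

Let $H=\ell^2(\mathbb Z_0^2)$, with basis $(e_p)$. Let $\mathcal D_n\subset H^{\otimes n}$ be the finitely supported tensors. Set $D_ke_p=s_k(p)e_{p+k}$, and extend $D_k$ to $\mathcal D_n$ by the Leibniz rule. Then $D_k^*=-D_{-k}$ on $\mathcal D_n$. Put

$$
S_n=\tfrac12\sum_kD_{-k}D_k,\qquad \mathcal E(f)=-\langle S_nf,f\rangle=\tfrac12\sum_k\|D_kf\|^2 .
$$

Write $u\in H^{\otimes n}$ as $\sum_pe_p\otimes u_p$ with $u_p\in H^{\otimes(n-1)}$, and define $(\Lambda u)_p=|p|u_p$.

**Proposition 5.** For each $n\ge1$, the operator $S_n$ is essentially self-adjoint on $\mathcal D_n$. Its closure satisfies

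$$
\|\Lambda^{(2-2\alpha)a}u\|\le (C_\alpha\theta^{-2})^a\,\|(-S_n)^au\|,\qquad 0\le a\le1, \tag{7}
$$

with $C_\alpha$ independent of $n$. In particular, $-S_n\ge c_\alpha\theta^2$.

*Proof. Step 1: a scalar inequality.* Assume inductively that $S_{n-1}$ is essentially self-adjoint. The induction starts with $S_0=0$ on $\mathbb C$. Let $\lambda>0$, and let $u,f\in H^{\otimes n}$ satisfy

$$
\langle u,(\lambda-S_n)\psi\rangle=\langle f,\psi\rangle\qquad\text{for all }\psi\in\mathcal D_n .
$$

We claim that $w(p)=\|u_p\|^2$ satisfies

$$
2\lambda w(p)-\mathcal Jw(p)\le2\|f_p\|\,\|u_p\|. \tag{8}
$$

For $\varphi\in\mathcal D_{n-1}$ we have

$$
S_n(e_p\otimes\varphi)=e_p\otimes\big(S_{n-1}-\tfrac12\nu(p)\big)\varphi+\sum_ks_k(p)\,e_{p+k}\otimes D_{-k}\varphi .
$$

Therefore, with $\lambda'=\lambda+\frac12\nu(p)$,

$$
\langle u_p,(\lambda'-S_{n-1})\varphi\rangle=\ell(\varphi):=\langle f_p,\varphi\rangle+\sum_ks_k(p)\langle u_{p+k},D_{-k}\varphi\rangle .
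$$

By Cauchy–Schwarz,

$$
|\ell(\varphi)|\le\|f_p\|\,\|\varphi\|+\Big(\sum_qJ(p,q)w(q)\Big)^{1/2}\big(2\mathcal E(\varphi)\big)^{1/2}.
$$

The sum is finite because $w$ is bounded. So $\ell$ extends continuously to the form domain of $S_{n-1}$. By the Riesz theorem there is $\tilde u$ in that domain with $\lambda'\langle\tilde u,\varphi\rangle+\mathcal E(\tilde u,\varphi)=\ell(\varphi)$ for all $\varphi$.

The difference $u_p-\tilde u$ is orthogonal to $(\lambda'-S_{n-1})\mathcal D_{n-1}$, which is dense by the induction hypothesis. Thus $u_p=\tilde u$, and we may take $\varphi=u_p$. Young's inequality gives

$$
\big(\lambda+\tfrac12\nu(p)\big)w(p)+\mathcal E(u_p)\le\|f_p\|\,\|u_p\|+\tfrac12\sum_qJ(p,q)w(q)+\mathcal E(u_p).
$$

The terms $\mathcal E(u_p)$ cancel, which proves (8).

*Step 2: essential self-adjointness.* Take $f=0$. Since $w$ is summable, it attains its maximum. At a maximum point $\mathcal Jw\le0$, so (8) forces $w\equiv0$. Hence $(\lambda-S_n)\mathcal D_n$ is dense. As $S_n$ is symmetric and nonpositive, this completes the induction.

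*Step 3: regularity.* Let $R_\lambda=(\lambda-S_n)^{-1}$ and $u=R_\lambda f$. Multiply (8) by $g_2(p)$ and sum over $p$. Since $\nu g_2$ is bounded and $w$ is summable, Tonelli's theorem and the symmetry of $J$ give $\sum g_2\,\mathcal Jw=\sum w\,\mathcal Jg_2$. By Lemma 4,

$$
c\,\theta^2\sum_p|p|^{-2\alpha}\|u_p\|^2\le2\sum_p|p|^{-2}\|f_p\|\,\|u_p\| .
$$

Consequently $\|\Lambda^{-\alpha}R_\lambda f\|\le M\|\Lambda^{\alpha-2}f\|$, where $M=C_\alpha\theta^{-2}$.

For $\varphi,\psi\in\mathcal D_n$, consider the entire function

$$
z\mapsto\langle R_\lambda\Lambda^{2-2\alpha-z}\varphi,\Lambda^{\bar z}\psi\rangle ,
$$

which is bounded on vertical strips. On $\operatorname{Re}z=-\alpha$ its modulus is at most $M\|\varphi\|\|\psi\|$. The same holds on $\operatorname{Re}z=2-\alpha$, since $R_\lambda$ is self-adjoint. The three lines theorem at $z=2-2\alpha$ gives $\|\Lambda^{2-2\alpha}R_\lambda\|\le M$.

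Thus $\|\Lambda^{2-2\alpha}u\|\le M\|(\lambda-S_n)u\|$ on the domain of $S_n$. Letting $\lambda\to0$ proves (7) for $a=1$, and the Löwner–Heinz inequality gives the other values of $a$. The spectral gap follows from $\Lambda\ge1$. ∎

## 3. The Euler term on Wiener chaos

Write $L^2(\mu)=\bigoplus_{n\ge0}\mathcal H_n$ for the chaos decomposition, and let $\mathcal P_n=\mathcal P\cap\mathcal H_n$. The map

$$
I_n(f)=(n!)^{-1/2}\sum f(p_1,\dots,p_n)\,{:}\,\omega_{p_1}\cdots\omega_{p_n}{:}
$$

is unitary from the symmetric tensors in $H^{\otimes n}$ onto $\mathcal H_n$. We have $\partial_pI_n(f)=\sqrt n\,I_{n-1}(f_p)$, and multiplication by $\omega_p$ equals $\partial_p^*+\partial_{-p}$.

The sum $\sum_ps_k(p)\partial_{-p-k}\partial_p$ vanishes, because the substitution $p\mapsto-p-k$ changes its sign. Therefore

$$
D_k=\sum_ps_k(p)\,\partial^*_{p+k}\partial_p. \tag{9}
$$

It follows that $D_kI_n=I_nD_k$ and $SI_n=I_nS_n$. Symmetrization commutes with $S_n$, so Proposition 5 applies to $S$ on $\mathcal P_n$.

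For $n\ge1$ and $a\in\mathbb R$, let $X_n^a$ be the Hilbert scale over $\mathcal H_n$ with norm $\|F\|_a=\|(-S)^aF\|$. Then $\mathcal E(F)=\|F\|_{1/2}^2$, and $\mathcal P_n$ is dense in $X_n^a$ for $a\le1$. By the spectral gap, the embeddings of the scale are bounded uniformly in $n$. Estimate (7) becomes

$$
\sum_p|p|^{2(2-2\alpha)a}\|\partial_pF\|^2\le Cn\|F\|_a^2,\qquad F\in\mathcal P_n,\quad 0\le a\le1. \tag{10}
$$

**Lemma 6.** The operator $A$ is skew-symmetric on $\mathcal P$ and maps $\mathcal P_n$ into $\mathcal H_{n-1}\oplus\mathcal H_{n+1}$. For $n\ge1$, $F\in\mathcal P_n$ and $G\in\mathcal P_{n+1}$, the following hold.

(i) If $a,a'\in[0,1]$ and $(2-2\alpha)(a+a')>1$, then $|\langle AF,G\rangle|\le C_{a,a'}\,n^{3/2}\|F\|_a\|G\|_{a'}$.

(ii) If $\alpha\le\frac12$, then $|\langle AF,G\rangle|\le C\sqrt n\,\|F\|_{1/2}\|G\|_{1/2}$.

*Proof.* Gaussian integration by parts gives

$$
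\int AF\,d\mu=\sum_{l+m+j=0}b(l,m)\int\partial_{-l}\partial_{-m}\partial_{-j}F\,d\mu .
$$

This vanishes, since $b(l,m)+b(m,j)+b(j,l)=0$ when $l+m+j=0$. As $A$ is a derivation commuting with complex conjugation, it is skew-symmetric. It reverses parity and raises the chaos order by at most one. By skew-symmetry it also lowers the order by at most one.

Only the creation part $\partial_l^*\partial_m^*$ of $\omega_l\omega_m$ contributes to $\langle AF,G\rangle$. We obtain the finite sum

$$
\langle AF,G\rangle=\sum_{l,m}b(l,m)\langle\partial_{l+m}F,\partial_l\partial_mG\rangle. \tag{11}
$$

For (i), put $r=(2-2\alpha)a$ and $r'=(2-2\alpha)a'$. By (2) and Cauchy–Schwarz,

$$
|\langle AF,G\rangle|^2\le C\Big(\sum_p|p|^{2r}\|\partial_pF\|^2\Big)\Big(\sum_{l,m}|l+m|^{2r'}\|\partial_l\partial_mG\|^2\Big).
$$

The last factor is at most $Cn\sum_l|l|^{2r'}\|\partial_lG\|^2$. Now apply (10) to both factors.

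For (ii), use the symmetry in $l,m$ to replace $b(l,m)$ in (11) by $-(l\wedge m)|l|^{-2}$. Substitute $l=-k$, $m=p+k$ and use (9):

$$
\langle AF,G\rangle=\theta^{-1}\sum_k|k|^\alpha\langle D_kF,\partial_{-k}G\rangle .
$$

Since $\alpha\le1-\alpha$, Cauchy–Schwarz and (10) with $a=\frac12$ give the claim. ∎

## 4. The Fokker–Planck equation

To determine the joint law of $\omega$ and $W$, we need a slightly more general equation. Let $h=(h_k)$ be finitely supported, with $h_{-k}=\overline{h_k}$ and $\ell^2$ norm $|h|$. Put $D_h=\sum_k h_kD_k$. This operator preserves each chaos, and

$$
\|D_hF\|\le\sqrt2\,|h|\,\|F\|_{1/2}. \tag{12}
$$

Write $\rho^n$ for the component of $\rho$ in $\mathcal H_n$, and put $\mathcal E(\rho)=\sum_{n\ge1}\mathcal E(\rho^n)$.

**Proposition 7.** Let $\rho$ be a weak solution of (4), with $L$ replaced by $L+iD_h$ and with $\rho_0\in L^2(\mu)$. Assume either that $\alpha<\frac12$, or that $\alpha=\frac12$ and the gradient estimate holds. Then $\int_0^T\mathcal E(\rho_t)\,dt<\infty$, and

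$$
\|\rho_t\|^2+2\int_0^t\mathcal E(\rho_s)\,ds=\|\rho_0\|^2+2\operatorname{Re}\int_0^t\langle iD_h\rho_s,\rho_s\rangle\,ds. \tag{13}
$$

In particular, $\|\rho_t\|^2\le e^{|h|^2t}\|\rho_0\|^2$, so the solution is unique in this class.

*Proof.* The component $\rho^0$ is constant in time and is not coupled to the others. For $n\ge1$, put $E_n=\int_0^T\|\rho_t^n\|_{1/2}^2\,dt$.

*Step 1: $E_n$ is finite and grows at most polynomially in $n$.*

Suppose first that $\alpha<\frac12$. Fix $\beta$ with $\frac1{2-2\alpha}<\beta<1$, and note that $\beta>\frac12$. For $0\le a\le\frac12$, let $\mathsf P(a)$ be the statement that the norms $\|\rho^n\|_{L^2(0,T;X_n^a)}$ are finite and bounded by a polynomial in $n$. By assumption, $\mathsf P(0)$ holds.

Assume $\mathsf P(a)$. By Lemma 6(i), skew-symmetry and density, for $F\in\mathcal P_n$,

$$
|\langle AF,\rho_t\rangle|\le Cn^{3/2}\|F\|_{\beta-a}\big(\|\rho_t^{n-1}\|_a+\|\rho_t^{n+1}\|_a\big),
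$$

where the term $\rho^{n-1}$ is absent if $n=1$. Since $\mathcal P_n$ is dense in $X_n^1$, the weak formulation extends to test functions in $X_n^1$. Together with (12), this shows that

$$
\partial_t\rho^n=S\rho^n+f^n\quad\text{in }X_n^{-1},\qquad f^n\in L^2(0,T;X_n^{a^+-1}),\qquad a^+=\min\big(a+1-\beta,\tfrac12\big),
$$

with norms of $f^n$ bounded by a polynomial in $n$.

By the spectral theorem, $\rho^n_t=e^{tS}\rho_0^n+\int_0^te^{(t-s)S}f_s^n\,ds$. The first term has norm at most $\|\rho_0\|$ in $L^2(0,T;X_n^{1/2})$. The second has norm at most $\|f^n\|_{L^2(0,T;X_n^{a^+-1})}$ in $L^2(0,T;X_n^{a^+})$, by Young's inequality for the kernels $\lambda e^{-\lambda t}$. Thus $\mathsf P(a^+)$ holds. Finitely many iterations give $\mathsf P(\frac12)$.

Suppose instead that the gradient estimate holds. For a.e. $t$ and all $F\in\mathcal P_n$,

$$
|\langle SF,\rho_t^n\rangle|=\tfrac12\Big|\sum_k\langle D_kF,D_k\rho_t\rangle\Big|\le\|F\|_{1/2}\Big(\tfrac12\sum_k\|D_k\rho_t\|^2\Big)^{1/2}.
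$$

The bound extends to $F\in X_n^1$. Taking for $F$ the spectral truncations of $\rho^n_t$ gives $\|\rho_t^n\|_{1/2}^2\le\frac12\sum_k\|D_k\rho_t\|^2$. So $E_n$ is bounded.

*Step 2: there is no flux from infinite chaos order.*

By Step 1 and Lemma 6(ii), we have $\rho^n\in L^2(0,T;X_n^{1/2})$ and $\partial_t\rho^n\in L^2(0,T;X_n^{-1/2})$. The Lions–Magenes lemma allows us to test the equation for $\rho^n$ against $\rho^n$. Sum over the first $n$ chaoses. By skew-symmetry, the terms containing $A$ telescope:

$$
\sum_{j=1}^n\Big[\tfrac12\|\rho_t^j\|^2-\tfrac12\|\rho_0^j\|^2+\int_0^t\Big(\mathcal E(\rho_s^j)-\operatorname{Re}\langle iD_h\rho_s^j,\rho_s^j\rangle\Big)ds\Big]=\operatorname{Re}\int_0^t\langle A\rho_s^n,\rho_s^{n+1}\rangle\,ds. \tag{14}
$$

By Lemma 6(ii), the right side has modulus at most $C\sqrt n\,(E_n+E_{n+1})$.

Put $Z_n=E_1+\dots+E_n$. Take $t=T$ in (14), and use $|\langle D_hF,F\rangle|\le\frac12\mathcal E(F)+|h|^2\|F\|^2$. We obtain

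$$
Z_n\le C_0+C\sqrt n\,(Z_{n+1}-Z_{n-1}),\qquad C_0=\|\rho_0\|^2+2|h|^2\int_0^T\|\rho_t\|^2dt .
$$

If $Z_n$ were unbounded, then $Z_{n+1}\ge(1+c/\sqrt n)Z_{n-1}$ for all large $n$. So $Z_n$ would grow at least like $e^{c'\sqrt n}$, contradicting Step 1.

Hence $\sum_n E_n<\infty$, and therefore $\liminf_n\sqrt n\,(E_n+E_{n+1})=0$. Letting $n\to\infty$ in (14) along a suitable subsequence gives (13). The last assertion follows from (12) and Gronwall's lemma. ∎

**Proof of Theorem 1.** Uniqueness and the energy identity are Proposition 7 with $h=0$. For the decay, apply the identity to $\rho-\bar\rho$ and use the spectral gap of Proposition 5.

Let $\alpha<\frac12$. The operator $L$ is dissipative on $\mathcal P$, because $\operatorname{Re}\langle LF,F\rangle=-\mathcal E(F)$. If $\eta$ is orthogonal to $(1-L)\mathcal P$, then $e^t\eta$ solves (4), and the energy identity forces $\eta=0$. By the Lumer–Phillips theorem, the closure of $L$ generates a contraction semigroup $P_t$. Then $P_t^*\rho_0$ solves (4).

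For $\alpha=\frac12$, existence is [FL2, Theorem 1.1]. That theorem provides, for every $\alpha>0$ and $\rho_0\in L^2(\mu)$, a weak solution satisfying the gradient estimate. ∎

## 5. Proof of Theorem 2

**Uniqueness.** Let $(\omega,W)$ be a solution. Fix $s$, a bounded $\mathcal F_s$-measurable random variable $G$, and $h$ as above. For $t\ge s$ put

$$
Y_t=\exp\Big(i\sum_k\overline{h_k}\,(W_t^k-W_s^k)+\tfrac12|h|^2(t-s)\Big).
$$

Since $GY_t$ is bounded, the formula

$$
\langle F,\eta_t\rangle=\mathbb E\big[G\,Y_t\,F(\omega(t))\big]
$$

defines $\eta_t\in L^2(\mu)$ with $|\eta_t|\le C\rho_t$. For $F\in\mathcal P$, Itô's formula gives

$$
d\big(Y_tF(\omega(t))\big)=Y_t\,(LF+iD_hF)(\omega(t))\,dt+dM_t .
$$

Here $M$ is a square-integrable martingale, because $\sup_t\|\rho_t\|<\infty$ and $\sum_k\|D_kF\|_{L^4(\mu)}^2<\infty$. Thus $\eta$ solves the equation of Proposition 7 on $[s,T]$. It follows that $\eta_t$ is determined by $\eta_s$, $h$ and $t-s$.

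Now take $0=t_0<\dots<t_j$, bounded measurable functions $\Phi_0,\dots,\Phi_j$, and vectors $h^1,\dots,h^j$. Applying the preceding statement on successive intervals shows that

$$
\mathbb E\Big[\Phi_0(\omega(0))\prod_{r=1}^j\Phi_r(\omega(t_r))\exp\Big(i\sum_k\overline{h^r_k}\,(W^k_{t_r}-W^k_{t_{r-1}})\Big)\Big]
$$

is determined by $\rho_0$. These expectations determine the law of $(\omega,W)$. If the spatial mean is retained, as in [FL1], it is $\mathcal F_0$-measurable and can be included in $\Phi_0$.

For $h=0$ we have $\eta_t=P_{t-s}^*\eta_s$. This says that $\mathbb E[F(\omega(t))\mid\mathcal F_s]=P_{t-s}F(\omega(s))$, which is the Markov property.

**Existence and Galerkin convergence.** The truncated Euler and transport fields in (5) are divergence free and preserve $\sum_{|p|\le N}|\omega_p|^2$. The Ornstein–Uhlenbeck part preserves $\mu$. So (5) has a global strong solution $\omega^N$ and leaves $\mu$ invariant. With initial law $\rho_0\mu$, Cauchy–Schwarz gives

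$$
\mathbb E|F(\omega^N(t))|\le\|\rho_0\|\,\|F\|\qquad\text{for all }F\in L^2(\mu). \tag{15}
$$

In Itô form, $\omega_p^N$ satisfies (3) up to a remainder. The remainder consists of the terms containing $\varepsilon_N$ and the tails of three convergent series: those defining $B_p$, $\nu(p)$ and the stochastic integral. For fixed $p$, it tends to zero uniformly in time, in probability, by (2), (15) and Doob's inequality.

The truncations of $B_p$ lie in the second chaos, so their moments of every order are bounded uniformly in $N$. By (15) and the Burkholder–Davis–Gundy inequality,

$$
\mathbb E|\omega_p^N(t)-\omega_p^N(s)|^4\le C_{p,T,\rho_0}|t-s|^2 .
$$

Hence the laws of $(\omega^N,W)$ are tight.

Let $(\omega,W)$ be a limit point. It has initial law $\rho_0\mu$ and satisfies (15). The process $W$ is Brownian for the joint filtration, since independence of its increments from the past passes to the limit. By (15), the series in (3) can be replaced by finite sums, with errors that are small in probability uniformly in $N$ and for the limit. The finite sums, including the stochastic integrals [KP], pass to the limit. So $(\omega,W)$ is a solution. Uniqueness now gives (a) and (b).

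**Point vortices.** In [FL1, Proposition 2.2 and §3] it is proved that the point vortex laws are tight in $C([0,T];H^{-1-})$. It is also proved there that every limit point solves (1), with initial law $\rho_0\mu$ and densities bounded by $\|\rho_0\|_\infty$. By (a), all limit points coincide. This proves (c). ∎

## 6. Proof of Theorem 3

In Steps 1–4, $(\omega,W)$ is the stationary solution.

**Step 1: high modes cannot be predicted.** We show that, for $0<\delta<1-2\alpha$,

$$
1-v_t(p)\le C_\delta\big(t^{-1}|p|^{-(2-2\alpha)}+|p|^{-\delta}\big). \tag{16}
$$

Note that $\omega(0)$ and $W$ are independent. For $0<r\le1$, define an operator $U_r$ on $L^2(\mathbb P)$ as follows. First condition on $\mathcal G$. Then multiply the $j$-th Wiener chaos in $W$ by $r^j$, treating $\omega(0)$ as a parameter. Each $U_r$ is a self-adjoint contraction, and $U_r\to U_1=\mathbb E[\,\cdot\mid\mathcal G]$ strongly as $r\uparrow1$.

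The operator $U_r$ preserves adaptedness, and for square-integrable $(\mathcal F_t)$-progressive $\zeta$,

$$
U_r\int_0^t\zeta_s\,dW_s^k=r\int_0^tU_r\zeta_s\,dW_s^k .
$$

To check both facts, test against the variables $g(\omega(0))Y_\phi$, where $g$ is bounded and $Y_\phi$ is the stochastic exponential of the Wiener integral of a deterministic $\phi$. These variables span a dense subspace of $L^2(\mathcal G)$, and $U_r(gY_\phi)=gY_{r\phi}$.

Applying $U_r$ to (3), we find that $\pi_p^r=U_r\omega_p$ satisfies

$$
d\pi_p^r=\Big(U_r[B_p(\omega)]-\tfrac12\nu(p)\pi_p^r\Big)dt+r\sum_ks_k(p)\pi_{p+k}^r\,dW^k. \tag{17}
$$

Let $w_t(p)=\mathbb E|\pi_p^r(t)|^2\le1$. By Itô's formula,

$$
\partial_tw(p)\le\mathcal J_rw(p)+2\|B_p\|,\qquad\text{where }\ \mathcal J_rg(p)=r^2\sum_qJ(p,q)g(q)-\nu(p)g(p).
$$

Put $y_t=t\,w_t-M(g_{2-2\alpha}+t\,g_\delta)$, with $g_m$ as in Lemma 4. Since $\mathcal J_rg\le\mathcal Jg$ for $g\ge0$,

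$$
\partial_ty(p)\le\mathcal J_ry(p)+1+2t\|B_p\|-cM\big(1+t|p|^{2-2\alpha-\delta}\big).
$$

As $2-2\alpha-\delta>1$, estimate (2) lets us choose $M$, independent of $r$ and $T$, so that $\partial_ty\le\mathcal J_ry$.

Let $y^*=\sup_{t\le T,\,p}\max(y_t(p),0)$, which is at most $T$. Since $y_0\le0$,

$$
y_t(p)\le\int_0^te^{-\nu(p)(t-s)}\,r^2\nu(p)\,y^*\,ds\le r^2y^* .
$$

For $r<1$ this forces $y^*=0$. As $r\uparrow1$ we have $w_t(p)\to1-v_t(p)$, which proves (16). In particular, $v_t(p)\to1$ as $|p|\to\infty$.

**Step 2: an equation for the error.** Subtract (17) with $r=1$ from (3), and apply Itô's formula. Then $v_0=0$, each $v_t(p)$ is Lipschitz in $t$, and

$$
|\partial_tv_t(p)-\mathcal Jv_t(p)|\le2\|B_p\|\,v_t(p)^{1/2}\qquad\text{for a.e. }t. \tag{18}
$$

Both $v_t(p)$ and $\mathcal Jv_t(p)$ are continuous in $t$. So (18) holds at every $t>0$ for the left Dini derivatives.

We compare $v$ with multiples of $\varphi_K(p)=|p|^2/(K^2+|p|^2)$. For $1\le|p|\le K$,

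$$
|\mathcal J\varphi_K(p)|+\|B_p\|\,\varphi_K(p)^{1/2}\le C|p|^2K^{-2\alpha},\qquad \sum_{|q|\ge K}J(p,q)\ge c|p|^2K^{-2\alpha}. \tag{19}
$$

The bound on $\mathcal J\varphi_K$ follows from (6), since the second differences of $\varphi_K$ are $O(\min(1,|k|^2/K^2))$. The bound involving $B_p$ follows from (2) and $2\alpha<1$. The last sum is at least

$$
\sum_{|k|\ge2K}s_k(p)^2=\tfrac12\theta^2|p|^2\sum_{|k|\ge2K}|k|^{-2-2\alpha}.
$$

**Step 3: the upper bound.** For $\tau>0$ and a large constant $M$, put

$$
K(t)=\big(M(t+\tau)\big)^{-1/(2-2\alpha)},\qquad \psi_t=2\varphi_{K(t)} .
$$

We have $v_0<\psi_0$, and $\psi_t(p)>1\ge v_t(p)$ whenever $|p|>K(t)$. So $v<\psi$ can fail for only finitely many $p$.

Suppose it fails. Let $t>0$ be the first time at which $v_t(p)=\psi_t(p)$ for some $p$. Then $|p|\le K=K(t)$ and $\mathcal Jv_t(p)\le\mathcal J\psi_t(p)$. By (18) and (19),

$$
\partial_t\psi_t(p)\le C|p|^2K^{-2\alpha},
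$$

with $C$ independent of $M$ and $\tau$. Direct differentiation gives $\partial_t\psi_t(p)\ge\frac M2|p|^2K^{-2\alpha}$. This is a contradiction if $M>2C$.

So $v<\psi$. Letting $\tau\to0$ gives $v_t(p)\le2|p|^2(Mt)^{1/(1-\alpha)}$.

**Step 4: the lower bound.** Fix $t_0>0$. Put $\tau=\frac12\min(t_0,1)$ and $K=M\tau^{-1/(2-2\alpha)}$. By (16), we can choose $M\ge1$, independent of $t_0$, so that $v_t(q)\ge\frac12$ for $t\ge\tau$ and $|q|\ge K$.

For $0<\epsilon\le\frac14$ and $t\in[t_0-\tau,t_0]$, put

$$
\chi_t=\epsilon\Big(1-\frac{2(t_0-t)}\tau\Big)\varphi_K .
$$

At time $t_0-\tau$ we have $\chi<0\le v$. Throughout the interval, $v_t(q)-\chi_t(q)\ge\frac14$ for $|q|\ge K$.

Suppose there is a first time $t$ at which $v_t(p)=\chi_t(p)$ for some $p$. Then $|p|<K$, and by (18) and (19),

$$
\partial_t\chi_t(p)\ge\mathcal J\chi_t(p)+\tfrac14\sum_{|q|\ge K}J(p,q)-2\|B_p\|\big(\epsilon\varphi_K(p)\big)^{1/2}\ge\big(c-C\sqrt\epsilon\big)|p|^2K^{-2\alpha}.
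$$

On the other hand, $\tau^{-1}\le K^{2-2\alpha}$ gives $\partial_t\chi_t(p)\le2\epsilon|p|^2K^{-2\alpha}$. This is a contradiction for small $\epsilon$, depending only on $\alpha$ and $\theta$.

Hence $v_{t_0}\ge\epsilon\varphi_K$, which is the lower bound in (a).

**Step 5: no strong solution.** Fix $t>0$. Let $E\in\mathcal G$ be the event that the conditional law of $\omega(t)$ given $\mathcal G$ is a point mass. On $E$ we have $\omega_p(t)=\mathbb E[\omega_p(t)\mid\mathcal G]$ for all $p$. Since $|\omega_p(t)|^2$ is exponentially distributed with mean one,

$$
\tfrac12\mathbb P(E)^2\le\mathbb E\big[\mathbf 1_E|\omega_p(t)|^2\big]\le1-v_t(p).
$$

Letting $|p|\to\infty$ gives $\mathbb P(E)=0$.

For a general initial density, weight the stationary solution by $\rho_0(\omega(0))$. The weight is $\mathcal F_0$-measurable, and the new marginal densities have norm at most $\|\rho_0\|$. So this produces a solution, and by Theorem 2 every solution has a law of this form. The weight is also $\mathcal G$-measurable, so it does not change conditional laws given $\mathcal G$. Thus no solution is a function of $(\omega(0),W)$.

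Finally, take two copies of $\omega$ that are conditionally independent given $\mathcal G$, as in the Yamada–Watanabe construction. They solve (3) with the same initial datum and the same noise, and they differ with positive probability. ∎

## References

[AC] S. Albeverio, A. B. Cruzeiro, Global flows with invariant (Gibbs) measures for Euler and Navier–Stokes two dimensional fluids, *Comm. Math. Phys.* 129 (1990).

[BG] M. Bagnara, L. Galeati, Refined uniqueness results for 2D Euler and gSQG with rough Kraichnan noise, arXiv:2601.05982.

[BGK] D. Bernard, K. Gawędzki, A. Kupiainen, Slow modes in passive advection, *J. Stat. Phys.* 90 (1998).

[CM] M. Coghi, M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity, arXiv:2308.03216.

[DD] G. Da Prato, A. Debussche, Two-dimensional Navier–Stokes equations driven by a space-time white noise, *J. Funct. Anal.* 196 (2002).

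[EG] G. Eyink, N. Goldenfeld, Beyond chaos: fluctuations, anomalies and spontaneous stochasticity in fluid turbulence, arXiv:2512.24469.

[Fa] A. Fannjiang, Convergence of passive scalars in Ornstein–Uhlenbeck flows to Kraichnan's model, arXiv:math-ph/0209011.

[F] F. Flandoli, Weak vorticity formulation of 2D Euler equations with white noise initial condition, *Comm. Partial Differential Equations* 43 (2018).

[FL1] F. Flandoli, D. Luo, $\rho$-white noise solution to 2D stochastic Euler equations, arXiv:1710.04017.

[FL2] F. Flandoli, D. Luo, Kolmogorov equations associated to the stochastic 2D Euler equations, arXiv:1803.05654.

[FL3] F. Flandoli, D. Luo, Convergence of transport noise to Ornstein–Uhlenbeck for 2D Euler equations under the enstrophy measure, *Ann. Probab.* 48 (2020).

[GGM] L. Galeati, F. Grotto, M. Maurelli, Anomalous regularization in Kraichnan's passive scalar model, arXiv:2407.16668.

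[GL] L. Galeati, D. Luo, Weak well-posedness by transport noise for a class of 2D fluid dynamics equations, arXiv:2305.08761.

[GP] M. Gubinelli, N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, *Probab. Theory Related Fields* 178 (2020).

[GT] M. Gubinelli, M. Turra, Hyperviscous stochastic Navier–Stokes equations with white noise invariant measure, *Stoch. Dyn.* 20 (2020).

[H] V. Hakulinen, Passive advection and the degenerate elliptic operators $M_n$, arXiv:math-ph/0210001.

[JL] S. Jiao, D. Luo, On the pathwise uniqueness of stochastic 2D Euler equations with Kraichnan noise and $L^p$-data, arXiv:2406.07167.

[KP] T. Kurtz, P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, *Ann. Probab.* 19 (1991).

[LR] Y. Le Jan, O. Raimond, Integration of Brownian vector fields, *Ann. Probab.* 30 (2002).

[Lo] E. N. Lorenz, The predictability of a flow which possesses many scales of motion, *Tellus* 21 (1969).

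[LT] D. Luo, B. Tang, Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus, arXiv:2611.12003.

[R] K. Rowan, The Obukhov–Corrsin spectrum of passive scalar turbulence through anomalous regularization, arXiv:2512.02853.

[SVY] S. Sethuraman, S. R. S. Varadhan, H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, *Comm. Pure Appl. Math.* 53 (2000).

[W] R. K. Wojciechowski, *Stochastic completeness of graphs*, Ph.D. thesis, City University of New York, 2008.
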